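# Three-dimensional stratified Couette flow is stable at size ν^{2/3} for every Richardson number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stably stratified Couette flow in the 3D Boussinesq equations is asymptotically stable under $H^6$ perturbations of size $c\nu^{2/3}$, on both $\mathbb T\times\mathbb R\times\mathbb T$ and $\mathbb T\times\mathbb R^2$. The Richardson and Prandtl numbers are arbitrary positive constants, and no localization or mean-zero condition is imposed. On the first domain the best known exponent was $11/12$. On the second, we answer a question of Chen and Zhang by obtaining the linear inviscid damping rates at size $\nu^{2/3}$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\mathbb D\in\{\mathbb T,\mathbb R\}$. On $\mathbb T\times\mathbb R\times\mathbb D$, perturbations of the flow $(y,0,0)$ with a stable linear temperature profile in $y$ satisfy

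$$
\begin{aligned}
&\partial_tu+y\partial_xu+u_2e_1+u\cdot\nabla u+\nabla P=\nu\Delta u-\beta\theta e_2,\qquad \nabla\cdot u=0,\\
&\partial_t\theta+y\partial_x\theta+u\cdot\nabla\theta=\kappa\Delta\theta+\beta u_2 .
\end{aligned}\tag{1}
$$

Here $\beta^2$ is the Richardson number and $\mathrm{Pr}=\nu/\kappa$ is the Prandtl number. The threshold problem asks for which $\alpha$ data of size $\nu^\alpha$ are stable. We write $\bar f$ for the $x$-average of $f$, and $f_{\ne}=f-\bar f$.

### Previous results

In two dimensions with $\beta>1/2$, Zhai and Zhao [1] obtained $\alpha=1/2$ by symmetrizing the system with time-dependent Fourier multipliers, following the linear work [2]. This was improved to $1/3$ in [3, 4]. In three dimensions without temperature, $\alpha=1$ is known [5]. For (1), the best results are the following.

* **On $\mathbb T\times\mathbb R\times\mathbb T$.** Coti Zelati, Del Zotto and Widmayer [6] obtained $\alpha=11/12$ for $\beta>1/2$ and $\kappa=\nu$, and $8/9$ if $\beta\gtrsim\nu^{-1/2}$. Their data lie in $H^{N}\cap W^{N+4,1}$ and have vanishing $(x,z)$-averages.
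* **On $\mathbb T\times\mathbb R^2$.** Chen and Zhang [7] allow size $\nu^{2/3}|\log\nu|^{-2-}$ for all $\beta>0$ and $\kappa\approx\nu$. They need a $W^{s,1}$ condition and obtain the damping rate $t^{-1}$ for $u_{2,\ne}$. For $\beta>1/2$ they obtain the linear rate $t^{-3/2}$ at size $\nu^{3/4+}$. They ask whether this rate holds at size $\nu^{2/3+}$, and whether the rate improves with $\beta$ as in the two-dimensional linear theory [8].

Two related systems include rotation. For Navier–Stokes–Coriolis, the known exponents are $5/6$ for $\mathbb D=\mathbb T$ and $2/3+$ for $\mathbb D=\mathbb R$ [9]. For a rotating fluid stratified in $z$, size $\nu^{2/3}|\log\nu|^{-1-}$ is allowed [10].

### The result

Set $\gamma=0$ if $\beta>1/2$, and $\gamma=\sqrt{1/4-\beta^2}$ if $\beta<1/2$. If $\beta=1/2$, fix any $\gamma\in(0,1/2)$. All constants may depend on $\beta,\mathrm{Pr},\gamma$, but not on $\nu$ or on time.

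**Theorem 1.** Let $\mathbb D\in\{\mathbb T,\mathbb R\}$, $\beta>0$ and $\mathrm{Pr}>0$. There are $\delta_0,C>0$ with the following property. If $0<\nu\le1$, $\nabla\cdot u_{\rm in}=0$ and
$$\varepsilon_0:=\|(u_{\rm in},\theta_{\rm in})\|_{H^6}\le\delta_0\nu^{2/3},$$
then the solution of (1) is global and tends to zero in $L^\infty$. Moreover, for all $t\ge0$,

$$\|u_{\ne}\|_{L^2}+\langle t\rangle^{\frac32-\gamma}\|u_{2,\ne}\|_{L^2}+\langle t\rangle^{\frac12-\gamma}\|\theta_{\ne}\|_{L^2}\le C\varepsilon_0e^{-\nu^{1/3}t/6},\tag{2}$$

$$\|(u,\theta)_{\ne}(t,x+ty,y,z)\|_{H^5}+\|(\bar u_2,\bar u_3,\bar\theta)\|_{H^5}+\|\bar u_1\|_{L^2}+\sum_{j=0}^2\nu^{j/6}\|\nabla^j\bar u_1\|_{L^\infty}\le C\varepsilon_0.\tag{3}$$

For $\mathbb D=\mathbb T$, this lowers $11/12$ to $2/3$. It also removes the conditions on $\beta$, $\mathrm{Pr}$, localization and averages. For $\mathbb D=\mathbb R$, it removes the logarithm and the localization, and answers both questions above affirmatively. The rates in (2) are those of [8], with an arbitrarily small loss at $\beta=1/2$. We do not claim that $2/3$ is sharp.

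Unlike [6, 7], we let derivatives of $\bar u_1$ grow. For $\mathbb D=\mathbb T$ and general data this is unavoidable. Take $\theta_{\rm in}=0$ and $u_{\rm in}=\varepsilon\phi(y)(\cos z,0,1)$ with $0\neq\phi\in C_c^\infty$. Then $u_3$ solves the heat equation and $u_1$ is a passive scalar. As $\nu/\varepsilon\to0$, the function $\varepsilon^{-1}u_1(\tau/\varepsilon)$ converges in $L^2$ to $\phi\cos(z-\tau\phi)$, whose $H^1$ norm is unbounded in $\tau$.

### Method

We start from the symmetrization of [1, 2], whose three-dimensional form appears in [6]. We change its exponent at the critical time, which covers every $\beta>0$. We also switch it off where dissipation dominates, in the spirit of [11]. The third unknown is the linearized Ertel potential vorticity, used in another geometry in [12].

The worst interaction, $\bar u_2\partial_y(u,\theta)_{\ne}$, is removed by a normal form based on $\beta\bar u_2\approx\partial_t\bar\theta$. This relation is used for the averaged equations in [7].

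For the $x$-averages we use a cubic correction of the energy instead of dispersive estimates. A correction of this kind, with the same balance $\varepsilon^{3/2}\ll\nu$, appears in [10] for waves whose temporal frequencies stay away from zero. Here these frequencies can vanish. We use exact triad coefficients, as in Ripa [13], and a quantitative analysis of space-time resonances in the sense of [14].

Throughout, integrals in frequency include sums over discrete variables.

## 2. The averaged internal waves

In this section functions depend on $(y,z)\in\mathbb R\times\mathbb D$, and $\xi=(\eta,l)$. Let $V=(v,\bar\theta)\in C([0,T];H^6)$, with $v=(v_y,v_z)$ divergence free, solve

$$\partial_tV+v\cdot\nabla V+(\nabla P+\beta\bar\theta e_y,\,-\beta v_y)=(\nu\Delta v,\kappa\Delta\bar\theta)-\nabla\cdot G.\tag{4}$$

Put $\|V\|_{\mathcal Z}=\|V\|_{L^\infty_tH^5}+\nu^{1/2}\|\nabla V\|_{L^2_tH^5}$.

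**Proposition 2.** There is $\delta_1>0$ such that $\|V\|_{L^\infty_tH^5}\le\delta_1\nu^{2/3}$ implies
$$\|V\|_{\mathcal Z}\lesssim\|V(0)\|_{H^5}+\nu^{-1/2}\|G\|_{L^2_tH^5}.$$

### Triads

For $s=\pm|\xi|$, set
$$\xi^\perp=(l,-\eta),\qquad E=2^{-1/2}(i\xi^\perp/s,\,1),\qquad \omega=l/s.$$
The two vectors $E$ form an orthonormal basis of the divergence-free states. Write $\hat V=\sum_\pm ZE$. Then
$$\partial_tZ=i\beta\omega Z+\mathcal R,$$
where $\mathcal R$ is the component along $E$ of the Fourier transform of
$$R=(\nu\Delta v,\kappa\Delta\bar\theta)-v\cdot\nabla V-\nabla\cdot G.$$

Below, integrals run over $\xi_1+\xi_2+\xi_3=0$ and over all signs. Put
$$S=s_1+s_2+s_3,\qquad \Phi=\omega_1+\omega_2+\omega_3,\qquad J=\xi_2^\perp\cdot\xi_3 .$$
The quantity $J$ is antisymmetric in the three indices. Since $2\xi_1\cdot\xi_3=s_2^2-s_1^2-s_3^2$, the bilinear product of $E_1$ and $E_3$ is $S(S-2s_2)/(4s_1s_3)$. Advection of mode 3 by mode 2 contributes the factor $-J/(\sqrt2s_2)$.

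Let $m(s)=(1+s^2)^5$. Symmetrizing gives $-2\langle v\cdot\nabla V,V\rangle_{H^5}=\int MZ_1Z_2Z_3$, where, for an absolute constant $c_0$,

$$M=c_0\frac{JS}{s_1s_2s_3}\sum_{\rm cyc}m(s_1)(s_2-s_3)=c_0\frac{JS}{s_1s_2s_3}\,m[s_1,s_2,s_3]\prod_{i<j}(s_i-s_j).\tag{5}$$

Here $m[s_1,s_2,s_3]$ is the second divided difference. Define the symmetric multipliers
$$\rho=\nu^{2/3}\max_j|\xi_j|,\qquad B=\frac{M}{\rho-i\beta\Phi}.$$

**Lemma 3.** On the region where $|\xi_1|\approx\mu$ is the smallest of the three lengths and $|\xi_2|\approx|\xi_3|\approx\lambda$,
$$\int|B|\,|f_1(\xi_1)f_2(\xi_2)f_3(\xi_3)|\lesssim\nu^{-1/3}\mu\langle\mu\rangle^2\Lambda\prod_j\|f_j\|_{L^2},\qquad\Lambda:=\lambda^2\langle\lambda\rangle^8 .$$

*Proof.* Fix the signs. By Cauchy–Schwarz, it suffices to cover the region by finitely many sets on each of which
$$\|B\|_{L^2(d\xi_1)}\lesssim\nu^{-1/3}\mu\langle\mu\rangle^2\Lambda,\tag{6}$$
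either uniformly in fixed $\xi_2$ or uniformly in fixed $\xi_3$.

We have $|m[s_1,s_2,s_3]|\lesssim\langle\lambda\rangle^8$ and
$$|S||s_2-s_3|\le|s_1||s_2-s_3|+|s_2^2-s_3^2|\lesssim\mu\lambda.$$
Hence
$$|M|\lesssim\Theta\mu\Lambda,\qquad \Theta:=|J|/(\mu\lambda)\lesssim1.\tag{7}$$

We also need a counting bound. Fix $\xi_3$, and let one continuous coordinate of $\xi_1$ vary. The equation $\Phi=\tau$ lifts to three quadratic equations in that coordinate and $s_1,s_2$:
$$s_1^2=|\xi_1|^2,\qquad s_2^2=|\xi_1+\xi_3|^2,\qquad l_1s_2+l_2s_1=(\tau-\omega_3)s_1s_2 .$$
Solutions with $s_1s_2\neq0$ and $\Phi'\ne0$ are nondegenerate, so Bézout's theorem allows at most eight of them. Changing variables along the line gives
$$\int\frac{|\Phi'|}{(|\Phi|+\rho)^2}\le\frac{16}\rho.\tag{8}$$
The same holds with $\xi_2$ fixed.

**Case $\mathbb D=\mathbb R$.** Where $|\Phi|\ge1/2$, we have $|B|\lesssim\mu\Lambda\rho^{-1/2}$ on a set of measure $O(\mu^2)$. This gives (6).

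Where $|\Phi|<1/2$, some $|\omega_j|$ is at most $5/6$. Since $|\nabla\omega|=\sqrt{1-\omega^2}/|\xi|$, it follows that $\max_j|\nabla\omega_j|\gtrsim1/\lambda$. Also $\nabla\omega_j\perp\xi_j$, so for $j=2,3$,
$$|\nabla\omega_1-\nabla\omega_j|\ge\max(|\nabla\omega_1|,|\nabla\omega_j|)\frac{|J|}{|\xi_1||\xi_j|}.$$
Thus $|\nabla_{\xi_1}\Phi|\gtrsim\Theta/\lambda$ for one of the two choices of fixed variable. On the corresponding set, (7) and (8) give
$$\int|B|^2d\xi_1\lesssim\mu^2\Lambda^2\lambda\int_{|\xi_1|\approx\mu}\frac{|\nabla_{\xi_1}\Phi|}{(|\Phi|+\rho)^2}d\xi_1\lesssim\nu^{-2/3}\mu^3\Lambda^2 .$$
This implies (6).

**Case $\mathbb D=\mathbb T$, some $l_i=0$.** Let $j,j'$ be the other two indices. Then $|J|=|s_il_j|$ and $|\Phi|=|l_j||s_j-s_{j'}|/|s_js_{j'}|$. So (5) gives $|M|\lesssim|\Phi|\lambda\Lambda$. Together with (7),
$$|B|\lesssim\Lambda\min(\lambda,\mu/\rho)\lesssim\nu^{-1/3}\mu^{1/2}\Lambda .$$
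The set $|\xi_1|\approx\mu$ has measure $O(\mu\langle\mu\rangle)$, so (6) follows.

**Case $\mathbb D=\mathbb T$, all $l_j\ne0$.** Now $\mu\gtrsim1$. Fix a small $c>0$. Where $|\Phi|\ge c\mu^{-3}$, we have $|B|\lesssim\mu\Lambda(\mu^3/\rho)^{1/2}$, which gives (6).

Suppose $|\Phi|<c\mu^{-3}$. Since $|\omega_1|\ge1/|\xi_1|$, we may assume $|\omega_2|\ge|\omega_1|/4$. From $|l_2|\le2|l_1l_3|$ and $|\xi_3|\le2|\xi_2|$ we get $|\omega_2|\le4|l_1||\omega_3|$. Hence $|\omega_3|\geq 1/(16|\xi_1|)$, and $|\omega_1\omega_2\omega_3|\gtrsim\mu^{-3}$.

Write $\omega'=\partial_\eta\omega$. Then $\eta\omega'=\omega^3-\omega$, and therefore
$$\eta_2(\omega_2'-\omega_1')+\eta_3(\omega_3'-\omega_1')=\sum_j(\omega_j^3-\omega_j)=3\omega_1\omega_2\omega_3+O(|\Phi|).$$
For small $c$, it follows that $|\partial_{\eta_1}\Phi|\gtrsim\mu^{-3}\lambda^{-1}$ for one of the two choices of fixed variable. Apply (8) and sum over the $O(\mu)$ values of $l_1$:
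$$\int|B|^2d\xi_1\lesssim\mu^2\Lambda^2\cdot\mu\cdot\mu^3\lambda/\rho\approx\nu^{-2/3}\mu^6\Lambda^2 .\qquad\square$$

*Proof of Proposition 2.* Sum Lemma 3 over dyadic $\mu\lesssim\lambda$. For the lowest frequency use $\sum_\mu\mu\langle\mu\rangle^2\|f_\mu\|_{L^2}\lesssim\|f\|_{H^4}$, where $f_\mu$ are the dyadic pieces of $f$. For the other two, use Cauchy–Schwarz in $\lambda$. This yields

$$
\begin{aligned}
\Big|\int BZ_1Z_2Z_3\Big|&\lesssim\nu^{-1/3}\|V\|_{H^5}^3,\\
\Big|\int\rho BZ_1Z_2Z_3\Big|&\lesssim\nu^{1/3}\|V\|_{H^5}\|\nabla V\|_{H^5}^2,\\
\Big|\int B\mathcal R_1Z_2Z_3\Big|&\lesssim\nu^{-1/3}\|R\|_{H^4}\|V\|_{H^5}\|\nabla V\|_{H^5}.
\end{aligned}
$$

The last bound holds whichever of the three frequencies is lowest.

By the first bound, $\mathcal E=\|V\|_{H^5}^2+\operatorname{Re}\int BZ_1Z_2Z_3$ is comparable to $\|V\|_{H^5}^2$. Since $M+i\beta\Phi B=\rho B$,
$$\mathcal E'+2\min(\nu,\kappa)\|\nabla V\|_{H^5}^2\le2\|G\|_{H^5}\|\nabla V\|_{H^5}+\operatorname{Re}\int B(\rho Z_1+3\mathcal R_1)Z_2Z_3 .$$
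Moreover $\|R\|_{H^4}\lesssim\nu^{2/3}\|\nabla V\|_{H^5}+\|G\|_{H^5}$. So the right side is at most
$$C\delta_1\nu\|\nabla V\|_{H^5}^2+C\|G\|_{H^5}\|\nabla V\|_{H^5}.$$
Take $\delta_1$ small and integrate in time. $\square$

## 3. Symmetrized variables

From now on $U=(u,\theta)$ is written in the moving coordinates $(x-ty,y,z)$, and $\nabla_L=(\partial_x,\partial_y-t\partial_x,\partial_z)$. For $\xi=(k,\eta,l)$ with $k\ne0$, set
$$\zeta=\eta-kt,\quad p=|(k,\zeta,l)|,\quad h=|(k,l)|,\quad q=(\nu/|k|)^{1/3}p,\quad D^2=\nu^{1/3}+\nu p^2 .$$
The function $p$ is convex in $t$, and $|\dot p|\le|k|$. Also
$$p\lesssim\langle\xi\rangle\langle t\rangle,\qquad h/p\lesssim\langle\xi\rangle/\langle t\rangle,\qquad D^{-1}\le\nu^{-1/6},\qquad D^{-1}p\le\nu^{-1/2}.\tag{9}$$

Put $\vartheta=\frac12+\gamma\in[\frac12,1)$. Our weight is
$$a=1+\frac{a_0}{(1+q)^2},\qquad a_0=(p/h)^{\frac12-\gamma\operatorname{sgn}\dot p}.$$
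It is Lipschitz in time, because $p=h$ when $\dot p=0$. Using $q^{1+\vartheta}\le(1+q)^2$ and $(1+\vartheta)/3\le\vartheta$, we obtain

$$1\le a\lesssim\min\{(p/h)^\vartheta,\nu^{-1/3}\},\qquad|\dot a|\lesssim\frac{|k|}pa,\qquad(a-1)p\le\nu^{-\frac{1+\vartheta}3}\Big(\frac{|k|}h\Big)^\vartheta\le\nu^{-2/3}.\tag{10}$$

The vectors $n=(-k\zeta,h^2,-l\zeta)/(hp)$ and $n_\perp=(l,0,-k)/h$ form an orthonormal basis of $(k,\zeta,l)^\perp$. The derivative $\dot n$ is parallel to $(k,\zeta,l)$ and has size at most $|k|/p$. Put
$$w=n\cdot\hat u=(p/h)\hat u_2,\qquad w_\perp=n_\perp\cdot\hat u,\qquad N=(N_u,N_\theta)=-\nabla_L\cdot(u\otimes U)_{\ne}.$$
Then (1) gives

$$
\begin{aligned}
\dot w&=-(\dot p/p+\nu p^2)w-\beta(h/p)\hat\theta+n\cdot\hat N_u,\\
\partial_t\hat\theta&=\beta(h/p)w-\kappa p^2\hat\theta+\hat N_\theta,\\
\dot w_\perp&=-(l/p)w-\nu p^2w_\perp+n_\perp\cdot\hat N_u .
\end{aligned}
$$

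Define $X$, supported on $k\neq0$, and the matrix $W$ by
$$X=W\hat U_{\ne}=\Big(a\,n\cdot\hat u,\ a\hat\theta,\ n_\perp\cdot\hat u+\frac l{\beta h}\hat\theta\Big).$$
Then $|W|\lesssim a$, and
$$|\hat U_{\ne}|\lesssim|X|,\qquad|\partial_t\hat U_{\ne}|\lesssim(h/p+\nu p^2)|X|+|\hat N|.\tag{11}$$
The equation becomes $\dot X=\mathcal LX+W\hat N$, where

$$\mathcal L=\begin{pmatrix}\frac{\dot a}a-\frac{\dot p}p-\nu p^2&-\beta\frac hp&0\\ \beta\frac hp&\frac{\dot a}a-\kappa p^2&0\\0&\frac{(\nu-\kappa)p^2l}{\beta ha}&-\nu p^2\end{pmatrix},\qquad|\mathcal L|\lesssim\frac hp+\nu p^2 .$$

We work on $[0,T]$ at two regularity levels $\sigma\in\{0,5\}$, with time weights $\chi_0=e^{\nu^{1/3}t}$ and $\chi_5=1$. Define

$$
\begin{aligned}
\|g\|_\sigma&=\|\langle\xi\rangle^\sigma\chi_\sigma g\|_{L^2_{t,\xi}},\\
\|Y\|_{\mathcal X_\sigma}&=\|\langle\xi\rangle^\sigma\chi_\sigma Y\|_{L^2_\xi L^\infty_t}+\|DY\|_\sigma,\\
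\|F\|_{\mathcal N_\sigma}&=\inf_{F=F'+F''}\Big(\|\langle\xi\rangle^\sigma\chi_\sigma F'\|_{L^2_\xi L^1_t}+\|D^{-1}F''\|_\sigma\Big).
\end{aligned}
$$

In the mixed norms, the time norm is taken first.

**Lemma 4.** If $\dot Y=\mathcal LY+F$, then $\|Y\|_{\mathcal X_\sigma}\lesssim\|\langle\xi\rangle^\sigma Y(0)\|_{L^2}+\|F\|_{\mathcal N_\sigma}$.

*Proof.* We prove the estimate for each fixed $\xi$. Let $K$ be a large constant, and let $I=\{t:q\le K\}$. This is an interval of length at most $2K\nu^{-1/3}|k|^{-2/3}$. Since $\nu p^2=\nu^{1/3}|k|^{2/3}q^2$, we have $\int_ID^2dt\lesssim_K1$.

Off $I$, we have $|k|/p\le K^{-3}\nu p^2$ and $\nu^{1/3}\le K^{-2}\nu p^2$. For $K$ large, $f=\chi_\sigma(Y_1,Y_2)$ therefore satisfies
$$\tfrac d{dt}|f|^2+cD^2|f|^2\le2|f||\chi_\sigma F|.$$
This gives the required estimate on each of the at most two intervals outside $I$.

On $I$ we have $a\approx a_0$. Put $g=(a_0/a)f$ and
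$$Q=|g|^2+2\psi\operatorname{Re}(g_1\overline{g_2}),\qquad\psi=b\dot p/h.$$
Here $b\in(0,1)$ is chosen so that $|\frac12-b\beta|=\gamma\sqrt{1-b^2}$. Explicitly, $b=1/(2\beta)$ if $\beta>\frac12$, $b=2\beta$ if $\beta<\frac12$, and $b=\frac{1-4\gamma^2}{1+4\gamma^2}$ if $\beta=\frac12$.

Since $|\psi|\le b$, we have $Q\approx|g|^2$. Cauchy–Schwarz also gives $\sqrt{1-b^2}\,\big||g_1|^2-|g_2|^2\big|\le Q$. Differentiating,

$$\dot Q=2\Big(b\beta-\frac12\Big)\frac{\dot p}p\big(|g_1|^2-|g_2|^2\big)-2\gamma\frac{|\dot p|}pQ+O\Big((|\dot\psi|+D^2)Q+|\chi_\sigma F|Q^{1/2}\Big).$$

The sum of the first two terms is nonpositive. As $\psi$ is monotone, $\int|\dot\psi|\,dt\le2$. Gronwall's inequality and $\int_ID^2dt\lesssim1$ give the required estimate on $I$.

For $Y_3$, repeat the argument with $Q=|\chi_\sigma Y_3|^2$. Its additional forcing is $O(D^2|Y_2|)$, which has just been controlled. $\square$

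## 4. The bootstrap and the averaged flow

Standard parabolic theory in the moving coordinates gives a unique local solution in $C_tH^6\cap L^2_tH^7$. It is smooth for $t>0$, and it continues as long as its $H^5$ norm stays bounded. Since $\partial_tU\in L^2_tH^5$ locally in time, the quantity
$$\mathcal B(T)=\|X\|_{\mathcal X_0}+\|X\|_{\mathcal X_5}+\|V\|_{\mathcal Z},\qquad V=(v,\bar\theta)=(\bar u_2,\bar u_3,\bar\theta),$$
is finite and continuous in $T$. Also $\mathcal B(0)\lesssim\varepsilon_0$, because $a(0,\xi)\lesssim\langle\xi\rangle$.

**Proposition 5.** Suppose that $\varepsilon_0\le\varepsilon$, that $\mathcal B(T)\le\varepsilon$, and that $\delta:=\nu^{-2/3}\varepsilon$ is small enough. Then $\mathcal B(T)\le C(\varepsilon_0+\delta\varepsilon)$.

We assume these hypotheses in this section and the next. Put $X^*(\xi)=\sup_te^{\nu^{1/3}t/5}|X(t,\xi)|$. Hölder's inequality between the two levels, and the definition of $D$, give

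$$\|\langle\xi\rangle^4X^*\|_{L^2}+\|\langle\xi\rangle^2X^*\|_{L^1}\lesssim\varepsilon,\qquad\|X\|_\sigma\le\nu^{-1/6}\varepsilon,\qquad\|pX\|_\sigma\le\nu^{-1/2}\varepsilon.\tag{12}$$

The average $V$ solves (4) with $G=\overline{(u_2,u_3)_{\ne}\otimes(u_2,u_3,\theta)_{\ne}}$. We have
$$\|G\|_{L^\infty_tH^5}\lesssim\varepsilon^2,\qquad \|G\|_{L^2_tH^5}\lesssim\nu^{-1/6}\varepsilon^2.$$
Proposition 2 therefore gives
$$\|V\|_{\mathcal Z}\lesssim\varepsilon_0+\delta\varepsilon.\tag{13}$$

Equation (4) also gives $\partial_t|\hat V|^2\le C\nu^{-1}|(v\otimes V+G)^\wedge|^2$. Hence $V^*=\sup_te^{-\nu^{1/3}t/5}|\hat V|$ satisfies
$$\|\langle\xi\rangle^5V^*\|_{L^2}\lesssim\varepsilon_0+\nu^{-2/3}\varepsilon^2\lesssim\varepsilon.\tag{14}$$

As in [6, 7], the lift-up term cancels in the equation for $r=\bar u_1+\bar\theta/\beta$:
$$\mathcal Tr:=(\partial_t+v\cdot\nabla-\nu\Delta)r=\nabla\cdot H,\qquad H=\frac{\kappa-\nu}\beta\nabla\bar\theta-\overline{(u_2,u_3)_{\ne}(u_1+\theta/\beta)_{\ne}} .$$
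Here $\|H\|_{L^2_tH^5}\lesssim\nu^{1/2}\varepsilon$.

**Lemma 6.** On $[0,T]$,
$$\|r\|_{L^\infty_tL^2}+\nu^{1/2}\|\nabla r\|_{L^2_tL^2}+\sum_{j=0}^2\nu^{j/6}\|\nabla^jr\|_{L^\infty_tL^\infty}\lesssim\varepsilon,\qquad\|r(t)\|_{H^5}\lesssim\varepsilon e^{\nu^{2/3}t/10}.$$

*Proof.* The $L^2$ bounds follow from the energy identity. The $H^5$ bound follows from the usual commutator estimate
$$\tfrac d{dt}\|r\|_{H^5}^2\le C\delta\nu^{2/3}\|r\|_{H^5}^2+C\nu^{-1}\|H\|_{H^5}^2 .$$

For the $L^\infty$ bound we use Nash's argument [15]. The propagator of $\mathcal T$ contracts $L^1$ and $L^\infty$. On $\mathbb R\times\mathbb D$ one has $\|f\|_{L^2}^2\lesssim\|f\|_{L^1}\|f\|_{H^1}$. So if $\mathcal Tf=0$ and $\|f\|_{L^1}\le1$, then $\phi=\|f\|_{L^2}^2$ satisfies $\phi'\le-2\nu(c\phi^2-\phi)$. Thus the propagator over a time $1/\nu$ is uniformly bounded from $L^1$ to $L^2$. Applying this to the adjoint equation, it is also bounded from $L^2$ to $L^\infty$.

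Now use Duhamel's formula from time $\max(0,t-1/\nu)$. The forcing contributes at most $C\nu^{-1/2}\|H\|_{L^2_tH^5}\lesssim\varepsilon$. Hence $\|r\|_{L^\infty}\lesssim\varepsilon$.

For the derivatives we use Bernstein's method. Let $\Psi=\sum_{j=0}^2\nu^{j/3}|\nabla^jr|^2$. Since $\|v\|_{W^{2,\infty}}\lesssim\varepsilon$ and $\|\nabla\cdot H\|_{W^{2,\infty}}\lesssim\|H\|_{H^5}$,

$$
\begin{aligned}
\mathcal T\Psi&\le(C\varepsilon-2\nu^{2/3})(\Psi-r^2)+C\Psi^{1/2}\|H\|_{H^5}\\
&\le-\tfrac12\nu^{2/3}\Psi+C\nu^{2/3}\varepsilon^2+C\nu^{-2/3}\|H\|_{H^5}^2 .
\end{aligned}
$$

The maximum principle gives $\Psi\lesssim\varepsilon^2$. $\square$

## 5. The nonzero modes

### Product estimates

We repeatedly use
$$\|\langle\xi\rangle^\sigma(\phi*g)\|_{L^2}\lesssim\|\langle\xi\rangle^5\phi\|_{L^2}\|\langle\xi\rangle^\sigma g\|_{L^2}.\tag{15}$$
For products with $r$, the Leibniz rule, (12) and Lemma 6 give, for $|\alpha|\le5$,
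$$\|\partial^\alpha(rU_{\ne})-r\partial^\alpha U_{\ne}\|_{L^2}\lesssim\|r\|_{H^5}\|U_{\ne}\|_{H^4}\lesssim\varepsilon^2e^{-\nu^{1/3}t/10}.\tag{16}$$
Let $f$ be a component of $\bar U$ or $U_{\ne}$, and let $g$ be a component of $U_{\ne}$. Then (15), (16) and $\|r\|_{L^\infty}\lesssim\varepsilon$ imply
$$\|\chi_\sigma fg\|_{L^\infty_tH^\sigma}+\nu^{1/6}\|\widehat{fg}\|_\sigma\lesssim\varepsilon^2.\tag{17}$$

Set $\phi_0=|\hat V|$ and $\phi_1=|\xi||\hat V|$. Then

$$
\begin{gathered}
\big\|\phi_0*|X|\big\|_\sigma\lesssim\nu^{-1/6}\varepsilon^2,\qquad
\big\|\phi_0*|pX|\big\|_\sigma+\big\|\phi_1*|X|\big\|_\sigma\lesssim\nu^{-1/2}\varepsilon^2,\\
\big\|\phi_1*|pX|\big\|_\sigma\lesssim\nu^{-5/6}\varepsilon^2.
\end{gathered}\tag{18}
$$

The first line follows from (12) and (15). For the second line, use $\|\phi_1\|_{L^1}\lesssim\varepsilon$ when $\sigma=0$ or when $X$ has the higher frequency. Otherwise use $\|pX\|_{L^1}\lesssim\langle t\rangle e^{-\nu^{1/3}t/5}\varepsilon\lesssim\nu^{-1/3}\varepsilon$ and $\|\phi_1\|_5\le\nu^{-1/2}\varepsilon$.

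The next lemma controls transport by $u_{2,\ne}$, including echoes.

**Lemma 7.** Let $\phi$ be either $|X|$, or a nonnegative function supported on $k=0$ with $\sup_t\|\langle\xi\rangle^5\phi\|_{L^2}\lesssim\varepsilon$. Then
$$\Big\|1_{k\ne0}\,ap\,\Big[\Big(\frac hp|X|\Big)*\phi\Big]\Big\|_{\mathcal N_\sigma}\lesssim\delta\varepsilon .$$

*Proof.* Write $ap=p+(a-1)p$. By (9), (12) and (15), the first part contributes at most $C\nu^{-1/2}\nu^{-1/6}\varepsilon^2=C\delta\varepsilon$.

For the second part, write $\xi=\xi'+\xi''$, where $\xi''$ is the frequency of $\phi$. Primes on symbols indicate where they are evaluated. Since $\vartheta<1$,
$$\sup_{t_0\in\mathbb R}\int_0^\infty|t-t_0|^{-\vartheta}e^{-\nu^{1/3}t/5}dt\lesssim\nu^{-(1-\vartheta)/3}.\tag{19}$$

*(i) Suppose $\sigma=5$ and $|\xi'|\le|\xi''|$.* By (9) and (10),
$$(a-1)p\,h'/p'\lesssim\nu^{-(1+\vartheta)/3}\langle\xi'\rangle\langle t\rangle^{-\vartheta}.$$
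Put $\langle\xi'\rangle X$ in $L^1_\xi$, and use (12) and (19). The weighted $L^1_tL^2_\xi$ norm is $O(\nu^{-2/3}\varepsilon^2)$. By Minkowski's inequality it dominates the $L^2_\xi L^1_t$ norm.

In all remaining cases $\langle\xi\rangle^\sigma\lesssim\langle\xi'\rangle^\sigma$. We also have $h'\lesssim h\langle\xi''\rangle$.

*(ii) Suppose $k''=0$.* Then $p\lesssim p'\langle\xi''\rangle$. As $a\lesssim p/h$, we get $ap\,h'/p'\lesssim p\langle\xi''\rangle^2$. Since $\|\langle\xi\rangle^2\phi\|_{L^1}\lesssim\varepsilon$, the contribution is at most $C\nu^{-1/2}\varepsilon\|X\|_\sigma\lesssim\delta\varepsilon$.

*(iii) Suppose $k''\ne0$, so that $\phi=|X|$.* Use $h'/p'\le(h'/|k'|)^\vartheta|t-\eta'/k'|^{-\vartheta}$ and $|k|\lesssim|k'|\langle\xi''\rangle$. With (10), these give
$$(a-1)p\,h'/p'\lesssim\nu^{-(1+\vartheta)/3}\langle\xi''\rangle^2|t-\eta'/k'|^{-\vartheta}.$$
By (19), the weighted time integral is bounded, pointwise in $\xi$, by
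$$C\nu^{-2/3}\Big(\langle\cdot\rangle^\sigma\sup_t\chi_\sigma|X|\Big)*\big(\langle\cdot\rangle^2X^*\big).$$
Young's inequality and (12) finish the proof. $\square$

At late times $r$ is not bounded uniformly in $H^5$, so it needs a separate estimate. Put $A=ap/h\geq1$, so that $X_1=A\hat u_{2,\ne}$.

**Lemma 8.** At each time, if $\bar g=0$, then $\|D^{-1}ap\,\widehat{rg}\|_{L^2}\lesssim\nu^{-1/2}\varepsilon\|A\hat g\|_{L^2}$.

*Proof.* Suppose $k=k'\ne0$, $L\ge1$ and $|\xi-\xi'|\le L$. We claim that
$$ap\lesssim(p+L^{1+\vartheta})A(\xi').\tag{20}$$

* If $p\le4L$, then $ap\lesssim p^{1+\vartheta}\lesssim L^{1+\vartheta}$.
* If $p>4L$ and $\zeta\zeta'\le0$, then $|\zeta|<p/4$. Hence $p\approx h$ and $a\approx1$.
* Otherwise $p\approx p'$, $q\approx q'$, and $\dot p,\dot p'$ have the same sign. Hence $a\lesssim a'(1+h'/h)^\vartheta$, and
$$ap/A(\xi')\lesssim h'(1+h'/h)^\vartheta\lesssim h+L^{1+\vartheta}.$$
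The last step uses that $h'\le2h$ or $h'\le2L$.

This proves (20).

Take a smooth Littlewood–Paley decomposition $r=\sum_{j\ge0}r_j$, with $\hat r_j$ supported in $|\xi|\le L_j=2^j\nu^{-1/6}$. Lemma 6 gives $\|r_j\|_{L^\infty}\lesssim4^{-j}\varepsilon$.

For each $k$, partition the $(\eta,l)$-plane into squares $\mathcal Q$ of side $L_j$. On $\mathcal Q$, the transform of $r_jg$ depends only on the restriction of $\hat g$ to the tripled square $3\mathcal Q$. Therefore
$$\|\widehat{r_jg}\|_{L^2(\mathcal Q)}\lesssim\|r_j\|_{L^\infty}\|\hat g\|_{L^2(3\mathcal Q)}.$$
By (9) and (20),
$$\sup_{\mathcal Q}D^{-1}ap\lesssim\nu^{-1/2}2^{j(1+\vartheta)}\inf_{3\mathcal Q}A .$$
Square and sum over $\mathcal Q$ and $k$. The remaining sum over $j$ converges because $1+\vartheta<2$. $\square$

### The normal form

Write $W=W_0+W_1$, where $W_0$ is $W$ with $a$ replaced by $1$. Set
$$\mathcal K=i\beta^{-1}\zeta W_1,\qquad\Pi=(\bar\theta U_{\ne})^\wedge,\qquad Y=X+\mathcal K\Pi .$$
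By (10) and $ah\lesssim p$,
$$|\mathcal K|\lesssim(a-1)p\le\nu^{-2/3},\qquad|\dot{\mathcal K}-\mathcal L\mathcal K|\lesssim p+\nu^{1/3}p^2.\tag{21}$$

The forcing $W\hat N$ contains the term $-\beta\mathcal K(\bar u_2U_{\ne})^\wedge$. In the equation for $Y$, this term cancels against the leading part of $\mathcal K(\partial_t\bar\theta\,U_{\ne})^\wedge$. Precisely, for $k\ne0$ we have $\dot Y-\mathcal LY=F_1+\dots+F_5$, where

$$
\begin{aligned}
F_1&=-iW\big(k\,\widehat{u_1U}+l\,\widehat{u_3U}\big)-i\zeta W_0(\bar u_2U_{\ne})^\wedge,\\
F_2&=-i\zeta W(u_{2,\ne}U)^\wedge,\\
F_3&=(\dot{\mathcal K}-\mathcal L\mathcal K)\Pi,\\
F_4&=\mathcal K\big((\partial_t\bar\theta-\beta\bar u_2)U_{\ne}\big)^\wedge,\\
F_5&=\mathcal K(\bar\theta\,\partial_tU_{\ne})^\wedge .
\end{aligned}
$$

We show that $\|\mathcal K\Pi\|_{\mathcal X_\sigma}$ and each $\|F_i\|_{\mathcal N_\sigma}$ are $O(\delta\varepsilon)$. Note that when $k''=0$, the numbers $p,p',|\xi''|$ are the side lengths of a triangle.

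**The correction and $F_3$.** By (21), (18) and $p\le p'+|\xi''|$,
$$\|D\mathcal K\Pi\|_\sigma+\|D^{-1}F_3\|_\sigma\lesssim\nu^{-1/2}\|\Pi\|_\sigma+\nu^{-1/6}\|p\Pi\|_\sigma\lesssim\delta\varepsilon .$$
For the supremum in time, we use Cauchy–Schwarz in $\xi''$ when $\sigma=0$ or $|\xi'|\ge|\xi''|$. In the other case we use $V^*$ and $X^*$. This gives

$$\langle\xi\rangle^\sigma\sup_t\chi_\sigma|\Pi|\lesssim\varepsilon\Big(\int\langle\xi''\rangle^{-10}\langle\xi'\rangle^{2\sigma}\sup_t|\chi_\sigma X(t,\xi')|^2d\xi''\Big)^{1/2}+(\langle\cdot\rangle^5V^*)*X^* .$$

By (12) and (14), the right side has $L^2$ norm $O(\varepsilon^2)$. Hence $\|\mathcal K\Pi\|_{\mathcal X_\sigma}\lesssim\delta\varepsilon$.

**The term $F_1$.** Its multipliers are $O(ah+p)=O(p)$, and each product contains a nonzero mode. By (9) and (17), $\|D^{-1}F_1\|_\sigma\lesssim\delta\varepsilon$.

**The term $F_2$.** We have $|\hat u_{2,\ne}|\le(h/p)|X|$. The components of $U$ are linear combinations of those of $U_{\ne}$, $V$ and $r$. Lemma 7 handles $U_{\ne}$, $V$ and $r1_{t\le\nu^{-2/3}}$.

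For $r1_{t>\nu^{-2/3}}$, apply Lemma 8 to $g=\partial^\alpha u_{2,\ne}$ with $|\alpha|\le\sigma$. This contributes $C\nu^{-1/2}\varepsilon\|X\|_\sigma\lesssim\delta\varepsilon$. When $\sigma=5$ there are also the commutators (16). Since $D^{-1}ap\lesssim\nu^{-5/6}$, they contribute at most
$$C\nu^{-5/6}\varepsilon^2\|e^{-\nu^{1/3}t/10}\|_{L^2(t>\nu^{-2/3})}\lesssim\varepsilon^2 .$$

**The term $F_4$.** By (4),
$$|(\partial_t\bar\theta-\beta\bar u_2)^\wedge|\lesssim|\xi|g_0,\qquad g_0=\nu\phi_1+|(v\otimes V+G)^\wedge|.$$
Using $|\xi''|\le p+p'$, we get
$$\|D^{-1}F_4\|_\sigma\lesssim\nu^{-2/3}\Big(\nu^{-1/2}\big\|g_0*|X|\big\|_\sigma+\nu^{-1/6}\big\|g_0*|pX|\big\|_\sigma\Big).$$
By (12), (15) and (18), the two norms on the right are bounded by constant multiples of, respectively,
$$\nu^{1/2}\varepsilon^2+\nu^{-1/6}\varepsilon^3\lesssim\nu^{1/2}\varepsilon^2,\qquad\nu^{1/6}\varepsilon^2+\nu^{-1/2}\varepsilon^3\lesssim\nu^{1/6}\varepsilon^2.\tag{22}$$
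Hence $\|D^{-1}F_4\|_\sigma\lesssim\delta\varepsilon$.

**The term $F_5$.** By (11),
$$|\partial_t\hat U_{\ne}|\lesssim(h/p)|X|+pg_1,\qquad g_1=\nu p|X|+|((u\otimes U)_{\ne})^\wedge|.$$
Lemma 7 handles the first term. For the second, $p'\le p+|\xi''|$ gives the bound
$$C\nu^{-2/3}\big(\nu^{-1/2}\|\phi_0*g_1\|_\sigma+\nu^{-1/6}\|\phi_1*g_1\|_\sigma\big).$$
By (15), (17) and (18), these two norms also obey (22). In the second one we put $\nabla V$ in $L^2_tH^5$ and use the $L^\infty_t$ bound in (17). Hence $\|F_5\|_{\mathcal N_\sigma}\lesssim\delta\varepsilon$.

Lemma 4, applied to $Y$, now gives $\|X\|_{\mathcal X_\sigma}\lesssim\varepsilon_0+\delta\varepsilon$ for $\sigma=0,5$. Together with (13), this proves Proposition 5. $\square$

## 6. Proof of Theorem 1

Take $\varepsilon=C_*\varepsilon_0$ with $C_*$ large, and then take $\delta_0$ small. Proposition 5 improves $\mathcal B(T)\le\varepsilon$ to $\mathcal B(T)\le\varepsilon/2$. By continuity, this bound holds throughout the lifespan. With Lemma 6, it bounds $\|U\|_{H^5}$ on bounded time intervals. So the solution is global, and (3) holds.

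By (9), $1+q\lesssim\langle\xi\rangle\langle\nu^{1/3}t\rangle$. Also $a^{-1}\le(1+q)^2(h/p)^{1/2-\gamma}$. Therefore
$$\langle t\rangle^{\frac32-\gamma}|\hat u_{2,\ne}|+\langle t\rangle^{\frac12-\gamma}|\hat\theta_{\ne}|\lesssim\langle\nu^{1/3}t\rangle^2\langle\xi\rangle^{7/2}|X| .$$
Together with (11) and (12), this gives (2).

It remains to prove decay in $L^\infty$. For $U_{\ne}$ this follows from (12). For the averages, the function $\phi(t)=\|\nabla V\|_{L^2}^2+\|\nabla r\|_{L^2}^2$ is integrable on $(0,\infty)$. The $H^1$ energy estimate gives
$$\phi'\le C\phi+C\nu^{-1}\big(\|G\|_{H^1}^2+\|H\|_{H^1}^2\big),$$
and the right side is integrable. Hence $\phi(t)\to0$. Since $V$ and $r$ are bounded in $L^2\cap W^{1,\infty}$, interpolation gives $\|(V,r)\|_{L^\infty}\to0$. $\square$
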